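\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Xp}{\mathbf{\Xi}_{\mathrm{p}}}
\newcommand{\AC}{\mu_{\mathrm{AC}}}
\newcommand{\IP}{\Psi^{\mathrm{IP}}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Finiteness, Sum Rule and Continuity of AC--Conductivity Measures of Lattice Fermions in Disordered Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bru and de Siqueira Pedra showed that the AC--conductivity of interacting lattice fermions in disordered media is a L\'evy measure, provided the interaction has a strong polynomial decay. They left open whether this measure is finite and whether a Gaussian term accompanies it. We remove the decay condition from their theorem and from Ohm and Joule's laws. For all locally gauge invariant short--range interactions and all temperatures, we then prove that the Gaussian term vanishes and that the measure is finite and obeys the $f$--sum rule. An example shows that gauge invariance cannot be omitted. For the Anderson model, in any dimension and at any non--zero disorder, we further prove that the conductivity measure has no atoms. In particular, there is no ballistic transport. The measure has a density whenever the spectrum is pure point.
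\end{abstract}

\tableofcontents

\section{Introduction}

Conductivity measures were introduced by Klein, Lenoble and M\"uller \cite{KLM} and studied for free fermions in \cite{KM1,KM2,BPH1,BPH2}. Bru and de Siqueira Pedra extended the notion to interacting fermions. Their main result \cite[Theorem 5.2]{BP2} represents the symmetric part of the macroscopic paramagnetic conductivity as
\begin{equation}\label{LK}
[\Xp(t)]_+=-\frac{t^2}{2}\mu(\{0\})+\int_{\R\setminus\{0\}}(\cos(t\nu)-1)\,\nu^{-2}\mu(\dd\nu)\ ,
\end{equation}
where $\mu$ is a finite, even, positive matrix--valued measure. The AC--conductivity measure is $\AC:=\nu^{-2}\mu$ on $\R\setminus\{0\}$. See also \cite[Section 6.6]{BP3}.

For pair potentials decaying like $r^{-\alpha}$, this theorem requires $\alpha>3d$ in dimension $d$, and the convergence of the finite volume measures \cite[Theorem 5.6]{BP2} requires $\alpha>4d$. Moreover, (\ref{LK}) allows the conductivity to grow like $t^2$ and $\AC$ to have infinite mass. Neither happens for free fermions in a random potential \cite{BPH2}. With interactions, the question is left open in \cite[Sections 4.3, 5.3]{BP2}, apart from a remark on small couplings. We obtain the following results:

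\begin{itemize}
\item The representation (\ref{LK}), the convergence of the finite volume measures, and Ohm and Joule's laws hold for \emph{all} short--range interactions. This covers the whole range $\alpha>d$ of summable pair potentials. The tail estimate $\AC([\nu,\infty))=o(\nu^{-2})$ of \cite{BP2} improves at the same time to $o(\nu^{-3})$.

\item For locally gauge invariant interactions, $\mu(\{0\})=0$ and $\AC$ is \emph{finite}. The full conductivity tensor, Hall part included, is the Fourier transform of a positive measure whose mass is given by the kinetic energy density. We need neither small couplings, nor clustering, nor uniqueness of the equilibrium state. Local gauge invariance is the condition under which the observables of \cite{BP2} are identified there with particle currents.

\item Without this condition the statement is false. We give a nearest neighbor interaction with $\mu(\{0\})\neq0$ at a positive temperature.

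\item For the Anderson model, the conductivity measure has \emph{no atoms}, whatever the spectral type. Hence the Drude weight is zero and $\AC$ exhausts the sum rule. If the spectrum is pure point, the measure is absolutely continuous. The existence of a density, and even the absence of atoms, were left open in \cite{KLM,KM1,KM2}. For pure point spectrum, the absence of ballistic motion is due to Simon \cite{Si}.
\end{itemize}

We do not prove the existence of a density in the presence of interactions or of continuous spectrum.

The $f$--sum rule and its connection with gauge invariance are classical in physics, see \cite{SWZ}. For the Anderson model it is in \cite{KM1}. For infinite interacting systems, the obstacle noted in \cite{BP2} is that current fluctuations might diverge. We avoid these fluctuations by applying the 2nd law, in the form given by Pusz and Woronowicz \cite{PW}, to the sum of a gauge generator and of time--integrated currents. Only the usual Lieb--Robinson bounds are needed.

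The absence of atoms comes from comparing forward and backward time averages, as in Hopf's argument in ergodic theory, combined with rank--one scattering theory and a theorem of Jak\v{s}i\'c and Last \cite{JL}. Absolute continuity rests on the spectral averaging estimate of Aizenman and Warzel \cite{AW}. It also requires that distinct eigenfunctions have distinct profiles, a problem raised in \cite{AW} and central to Klopp's decorrelation estimates \cite{Kl}.

The principal results are Theorems \ref{thm LK}, \ref{thm sum}, \ref{thm example} and \ref{thm Anderson}. The sections are arranged in this way:
\begin{itemize}
\item Section \ref{sec setup} recalls the model.
\item Section \ref{sec Ohm} states Ohm and Joule's laws.
\item Section \ref{sec measure} contains the results on the conductivity measure.
\item Section \ref{sec epilogue} draws the consequences for the L\'evy process proposed in \cite{BP2}.
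\item Section \ref{sec proofs} contains the remaining proofs.
\end{itemize}

\begin{notation}\mbox{}\newline
The letter $D$ stands for finite constants that may change from line to line. They never depend on the realization of the disorder or on the space scale $l$. For a real matrix, $[\Upsilon]_+:=(\Upsilon+\Upsilon^{\mathrm t})/2$. Positive matrices are understood to be positive semi--definite.
\end{notation}

\section{$C^*$--Dynamical Systems for Interacting Fermions}\label{sec setup}

\subsection{Short--Range Interactions in Disordered Media}

We work in the setting of \cite[Section 3]{BP2}. Let $\Lambda_l:=\Z^d\cap[-l,l]^d$, and let $\{e_k\}$ and $\{\ee_x\}$ be the canonical bases of $\R^d$ and $\ell^2(\Z^d)$. A realization $\omega=(\omega_1,\omega_2)\in\Omega$ of the disorder consists of a function $\omega_1$ from sites to $[-1,1]$ and a function $\omega_2$ from nearest neighbor bonds to the closed unit disc. Its law is any measure that is ergodic under the translations $\chi_x^{(\Omega)}$. The expectation is denoted by $\E$. For fixed $\vartheta,\lambda\geq0$, the one--particle Hamiltonian $h$ has the matrix elements
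\[
h_{x,x}=2d+\lambda\omega_1(x)\ ,\qquad h_{x,x+e_k}=\overline{h_{x+e_k,x}}=-1-\vartheta\omega_2(\{x,x+e_k\})\ ,
\]
all others being zero. We mostly omit $\omega$ from the notation.

Let $\mathcal U$ be the CAR algebra generated by $a_{x,\mathrm s}$, where $x\in\Z^d$ and $\mathrm s$ belongs to a finite set $\mathrm S$ of spins. Its local subalgebras are $\mathcal U_\Lambda$, its translations are $\chi_x$, and $n_x:=\sum_{\mathrm s}a_{x,\mathrm s}^*a_{x,\mathrm s}$. Fix a non--increasing function $\mathbf F:[0,\infty)\to(0,\infty)$ with
\[
\sum_x\mathbf F(|x|)<\infty\ ,\qquad \sum_z\mathbf F(|x-z|)\mathbf F(|z-y|)\leq D\,\mathbf F(|x-y|)\ .
\]
An example is $\mathbf F(r)=(1+r)^{-\alpha}$ with $\alpha>d$. A family $\Psi$ of even self--adjoint elements $\Psi_\Lambda\in\mathcal U_\Lambda$, indexed by finite sets, is a \emph{short--range interaction} if
\[
\|\Psi\|_{\mathcal W}:=\sup_{x,y}\sum_{\Lambda\supset\{x,y\}}\frac{\|\Psi_\Lambda\|}{\mathbf F(|x-y|)}<\infty\ .
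\]
The interparticle interaction $\IP$ is an arbitrary translation invariant short--range interaction. The additional polynomial decay of \cite{BP2} is \emph{never} assumed. As in \cite[Section 4.1]{BP2}, $\IP$ is \emph{locally gauge invariant} if
\begin{equation}\label{gauge}
\sum_\Lambda[\IP_\Lambda,n_x]=0\ ,\qquad x\in\Z^d\ .
\end{equation}
Density--density, Hubbard and spin exchange interactions have this property.

Let $\Phi$ be the sum of $\IP$ and of the second quantization of $h$. Then $\|\Phi\|_{\mathcal W}\leq D$. It defines a $C_0$--group $\tau$ of automorphisms whose generator acts on local elements by $\delta(B)=i\sum_\Lambda[\Phi_\Lambda,B]$.

A state $\varrho$ obeys the 2nd law, or is \emph{passive}, if no cyclic process extracts work from it. By \cite[Theorems 1.1, 2.1]{PW}, a passive state is $\tau$--invariant and satisfies
\begin{equation}\label{passive}
-i\varrho(U^*\delta(U))\geq0
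\end{equation}
for all unitaries $U\in\mathrm{Dom}(\delta)$ in the connected component of the identity. KMS states and ground states are passive. Throughout the paper, $\varrho\equiv\varrho^{(\omega)}$ is passive and is a random invariant state in the sense of \cite{BP2}: the map $\omega\mapsto\varrho^{(\omega)}$ is weak$^*$ measurable and $\varrho^{(\chi_x^{(\Omega)}\omega)}=\varrho^{(\omega)}\circ\chi_x$.

\subsection{Electromagnetic Fields and Currents}

We label the bond between $x$ and $x+e_k$ by $b=(x,k)$. Its current and kinetic energy observables are
\[
I_b:=i(T_b-T_b^*)\ ,\quad P_b:=T_b+T_b^*\ ,\quad\text{where}\quad T_b:=h_{x+e_k,x}\sum_{\mathrm s}a^*_{x+e_k,\mathrm s}a_{x,\mathrm s}\ .
\]
For a finitely supported real function $u$ on bonds, let $I(u):=\sum_bu_bI_b$. A \emph{profile} is a compactly supported Riemann integrable map $g:\R^d\to\R^d$. It defines the bond functions $g^{(l)}_{(x,k)}:=g_k(x/l)$.

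The vector potential $\mathbf A(t,x)$ belongs to $C_0^\infty(\R\times\R^d;\R^d)$ and vanishes for $t\notin(t_0,t_1)$. We allow it to be multiplied by the indicator function of a cube in $x$, so as to include fields that are homogeneous in a box. The electric field is $E_{\mathbf A}:=-\partial_t\mathbf A$. At space scale $l\geq1$ and strength $\eta$, minimal coupling replaces $T_b$ with $\e^{-i\eta A_b(t)}T_b$, where
\[
A_{(x,k)}(t):=\int_0^1\mathbf A_k(t,(x+re_k)/l)\,\dd r\ .
\]
This adds to the energy the local element
\[
W_t:=\sum_b\big\{(\cos(\eta A_b(t))-1)P_b-\sin(\eta A_b(t))I_b\big\}\ .
\]
The perturbed dynamics $\tau_{t,s}$ satisfies
\begin{equation}\label{Duhamel}
\tau_{t,s}(B)=\tau_{t-s}(B)+\int_s^t\tau_{r-s}\big(i[W_r,\tau_{t,r}(B)]\big)\,\dd r\ ,
\end{equation}
and the state at time $t\geq t_0$ is $\rho_t:=\varrho\circ\tau_{t,t_0}$. We use the Lieb--Robinson bound \cite{BP1,BP3}: for even $B\in\mathcal U_\Lambda$ and $B'\in\mathcal U_{\Lambda'}$,
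\begin{equation}\label{LR}
\|[B',\tau_{t,s}(B)]\|\leq D\e^{D|t-s|}\|B\|\,\|B'\|\sum_{x\in\Lambda,\,y\in\Lambda'}\mathbf F(|x-y|)\ ,
\end{equation}
uniformly in $\omega$, $l$ and $\eta$. The case $\eta=0$ is that of $\tau_{t-s}$. For overlapping sets the bound is trivial.

The increment of the total current through $b$, and the work done by the field, are
\begin{align*}
j_b(t)&:=\rho_t\big(\cos(\eta A_b(t))I_b+\sin(\eta A_b(t))P_b\big)-\varrho(I_b)\ ,\\
\mathbf L(t)&:=\int_{t_0}^t\rho_s(\partial_sW_s)\,\dd s\ .
\end{align*}
The work done on the thermal currents is $\mathbf L_{\mathrm{th}}(t):=-\eta\varrho(I(A(t)))$. It vanishes for $t\geq t_1$, and $\mathbf L(t)$ is then the heat produced by the cyclic process.

\section{Macroscopic Ohm and Joule's Laws}\label{sec Ohm}

For self--adjoint $B,C\in\mathcal U$, define the response function
\[
\rr(B,C;t):=\int_0^t\varrho\big(i[B,\tau_s(C)]\big)\,\dd s\ .
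\]
The microscopic and macroscopic paramagnetic conductivities are
\begin{align*}
\{\Xi_{\mathrm p,l}(t)\}_{k,q}&:=\frac1{|\Lambda_l|}\sum_{x,y\in\Lambda_l}\rr(I_{(y,q)},I_{(x,k)};t)\ ,\\
\{\Xp(t)\}_{k,q}&:=\sum_{z\in\Z^d}\E\big[\rr(I_{(z,q)},I_{(0,k)};t)\big]\ .
\end{align*}
The diamagnetic and the total conductivity are\footnote{In our convention the row index is the direction of the current, so $\Xp$ is the transpose of the matrix of \cite{BP2}. This does not affect (\ref{LK}). Also, $\mathbf K=-\mathbf\Xi_{\mathrm d}$ in the notation of \cite{BP2}. The sign is the one dictated by minimal coupling.}
\[
\mathbf K_{k,q}:=-\delta_{k,q}\,\E[\varrho(P_{(0,k)})]\ ,\qquad \sigma(t):=\mathbf K+\Xp(t)\ .
\]

\begin{theorem}[Macroscopic charge transport coefficients]\label{thm coeff}\mbox{}\newline
One has $\Xp\in C^3(\R;\mathcal B(\R^d))$. Almost surely, $\Xi_{\mathrm p,l}$ and its first two derivatives converge to those of $\Xp$, uniformly on compacta, as $l\to\infty$.
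\end{theorem}

\begin{proof}
Use Lemma \ref{lem bound}, and Lemma \ref{lem ergodic} with the profiles $\one_{[-1,1]^d}e_q$ and $\one_{[-1,1]^d}e_k$.
\end{proof}

\begin{theorem}[Macroscopic Ohm and Joule's laws]\label{thm Ohm}\mbox{}\newline
Let $J(t,x):=\int_{t_0}^t\sigma(t-s)E_{\mathbf A}(s,x)\dd s$. On a set of full measure, the following holds for all $\mathbf A$, all $t\geq t_0$ and all profiles $g$.\newline
\emph{(i)} Ohm's law:
\[
\lim_{(\eta,l^{-1})\to(0,0)}\frac1{\eta l^d}\sum_bg_b^{(l)}j_b(t)=\int_{\R^d}\langle g(x),J(t,x)\rangle\,\dd x\ .
\]
\emph{(ii)} Joule's law:
\[
\lim_{(\eta,l^{-1})\to(0,0)}\frac{\mathbf L(t)-\mathbf L_{\mathrm{th}}(t)}{\eta^2l^d}=\int_{\R^d}\int_{t_0}^t\langle E_{\mathbf A}(s,x),J(s,x)\rangle\,\dd s\,\dd x\ .
\]
\end{theorem}

\begin{proof}
See Section \ref{sec response}.
\end{proof}

\section{AC--Conductivity Measure From the 2nd Law}\label{sec measure}

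\subsection{L\'evy--Khintchine Representation}

For self--adjoint $B,C\in\mathrm{Dom}(\delta)$, let
\[
\qq(B,C):=-\varrho\big(i[B,\delta(C)]\big)\ ,\qquad Y_t(B):=\int_0^t\tau_s(B)\,\dd s\ .
\]

\begin{lemma}[The 2nd law at second order]\label{lem q}\mbox{}\newline
The real bilinear form $\qq$ is symmetric, $\tau$--invariant and positive. Moreover,
\begin{align}
\rr(B,C;-t)&=\rr(C,B;t)\ ,\qquad \partial_t^2\rr(B,C;t)=-\qq(B,\tau_t(C))\ ,\label{q1}\\
\qq(B,Y_t(C))&=\rr(\delta(B),C;t)\ ,\label{q2}\\
\qq(Y_s(B),Y_t(C))&=\rr(B,C;t-s)-\rr(B,C;t)-\rr(C,B;s)\ .\label{q3}
\end{align}
\end{lemma}

\begin{proof}
Since $\varrho\circ\delta=0$, we have $\qq(B,C)=\varrho(i[\delta(B),C])$. This gives symmetry and (\ref{q2}). For $U=\e^{i\epsilon B}$,
\[
U^*\delta(U)=i\int_0^\epsilon\e^{-irB}\delta(B)\e^{irB}\dd r=i\epsilon\delta(B)+\frac{\epsilon^2}2[B,\delta(B)]+\mathcal O(\epsilon^3)\ .
\]
Hence (\ref{passive}) gives $\qq(B,B)\geq0$. Invariance and (\ref{q1}) follow from the definitions and the stationarity of $\varrho$. Finally, $\delta(Y_t(C))=\tau_t(C)-C$. With $\dot\rr:=\partial_t\rr(B,C;\cdot)$, the left side of (\ref{q3}) is thus $-\int_0^s(\dot\rr(t-r)-\dot\rr(-r))\dd r$, which equals the right side.
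\end{proof}

\begin{theorem}[L\'evy--Khintchine representation for all short--range interactions]\label{thm LK}\mbox{}\newline
There is a unique finite even measure $\mu$, with values in the positive real matrices, such that (\ref{LK}) holds. It satisfies $\AC([\nu,\infty))=o(\nu^{-3})$ as $\nu\to\infty$. The function $[\Xi_{\mathrm p,l}]_+$ has the same representation with a measure $\mu_l$. Almost surely, $\int f\dd\mu_l\to\int f\dd\mu$ for all bounded continuous $f$.
\end{theorem}

\begin{proof}
Let $w\in\R^d$ and $B:=|\Lambda_l|^{-1/2}\sum_{x\in\Lambda_l}\sum_kw_kI_{(x,k)}$. By Lemma \ref{lem q}, the function
\[
-\partial_t^2\langle w,\Xi_{\mathrm p,l}(t)w\rangle=\qq(B,\tau_t(B))
\]
is continuous, even and positive definite. By Bochner's theorem it is the Fourier transform of a finite even positive measure $\mu_{l,w}$. Theorem \ref{thm coeff} and L\'evy's continuity theorem show that $\mu_{l,w}$ converges weakly to a measure $\mu_w$ with Fourier transform $\hat\mu_w=-\partial_t^2\langle w,\Xp w\rangle$. Polarization in $w$ defines $\mu_l$ and $\mu$.

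The functions $[\Xp]_+$ and $[\Xi_{\mathrm p,l}]_+$ are even and vanish at $0$. Two integrations therefore yield the representations, and two differentiations yield uniqueness. Since $\hat\mu_w$ is even and $C^1$, we have $\hat\mu_w(0)-\hat\mu_w(t)=o(t)$. Thus
\[
\mu_w(\{|\nu|\geq2/s\})\leq\frac1s\int_{-s}^s(\hat\mu_w(0)-\hat\mu_w(t))\,\dd t=o(s)\ ,\qquad s\to0^+,
\]
which gives the tail estimate.
\end{proof}

\subsection{Finiteness and the Sum Rule}

\begin{theorem}[Finite conductivity measure and $f$--sum rule]\label{thm sum}\mbox{}\newline
Assume (\ref{gauge}). There is a unique finite measure $\Sigma$, with values in the positive complex $d\times d$ matrices, such that
\[
\sigma(t)=\int_\R\e^{it\nu}\,\Sigma(\dd\nu)\ ,\qquad t\in\R\ .
\]
\emph{(i)} No Gaussian term: $\mu(\{0\})=0$, and $\AC=\mathrm{Re}\,\Sigma$ on $\R\setminus\{0\}$, the real part being taken entrywise.\newline
\emph{(ii)} Sum rule: the Drude weight $\Sigma(\{0\})$ is a positive real matrix, and
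\[
\AC(\R\setminus\{0\})+\Sigma(\{0\})=\mathbf K\leq|\mathrm S|(1+\vartheta)\one\ .
\]
\emph{(iii)} Heat production: for $t\geq t_1$, the limit in Theorem \ref{thm Ohm} (ii) equals
\[
\frac12\int_{\R^d}\dd x\int_\R\langle\hat E(\nu,x),\Sigma(\dd\nu)\hat E(\nu,x)\rangle\ ,\qquad\hat E(\nu,x):=\int_\R\e^{-i\nu s}E_{\mathbf A}(s,x)\,\dd s\ .
\]
\end{theorem}

\begin{proof}
For a finitely supported $f:\Z^d\to\R$, let $N(f):=\sum_xf(x)n_x$ and $(\nabla f)_{(x,k)}:=f(x+e_k)-f(x)$. Then $[N(f),T_b]=(\nabla f)_bT_b$. Together with (\ref{gauge}), this gives
\[
\delta(N(f))=-I(\nabla f)\ ,\qquad\qq(N(f),N(f))=-\sum_b(\nabla f)_b^2\,\varrho(P_b)\ .
\]
Take times $s_1,\dots,s_m$ and bond functions $u_1,\dots,u_m$. Apply the positivity of $\qq$ to
\[
-N(f)+\sum_jY_{s_j}(I(u_j))\ .
\]
By (\ref{q2})--(\ref{q3}) we obtain
\begin{align}
0\leq{}&-\sum_b(\nabla f)_b^2\,\varrho(P_b)+\sum_{i,j}\rr\big(I(u_i),I(u_j);s_j-s_i\big)\notag\\
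&+2\sum_j\rr\Big(I\Big(\nabla f-\sum_iu_i\Big),I(u_j);s_j\Big)\ .\label{key}
\end{align}

Let $w_1,\dots,w_m\in\R^d$, $w:=\sum_jw_j$, and $\psi,\varphi\in C_0^\infty(\R^d;\R)$. Choose $f(x)=l\psi(x/l)$ and $u_j=(\varphi w_j)^{(l)}$. Then $\|\nabla f-(\nabla\psi)^{(l)}\|_2=\mathcal O(l^{d/2-1})$. Divide (\ref{key}) by $l^d$ and let $l\to\infty$ for a typical $\omega$. Lemmata \ref{lem bound} and \ref{lem ergodic} give
\begin{align}
0\leq{}&\int\langle\nabla\psi,\mathbf K\nabla\psi\rangle\,\dd x+\|\varphi\|_2^2\sum_{i,j}\langle w_j,\Xp(s_j-s_i)w_i\rangle\notag\\
&+2\sum_j\int\varphi\,\langle w_j,\Xp(s_j)(\nabla\psi-\varphi w)\rangle\,\dd x\ .\label{key2}
\end{align}

We now make $\varphi w$ almost a gradient by letting it oscillate in the direction $w$. Fix a non--zero $\varphi_0\in C_0^\infty(\R^d;\R)$ and put
\[
\psi(x)=n^{-1}\varphi_0(x)\sin(n\langle w,x\rangle)\ ,\qquad\varphi(x)=\varphi_0(x)\cos(n\langle w,x\rangle)\ .
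\]
As $n\to\infty$, $\|\nabla\psi-\varphi w\|_2\to0$, while $\|\varphi\|_2$ has a strictly positive limit. This also holds if $w=0$. Hence (\ref{key2}) yields
\[
\sum_{i,j}\langle w_j,\sigma(s_j-s_i)w_i\rangle\geq0\ .
\]
By (\ref{q1}) and Theorem \ref{thm coeff}, $\sigma(-t)=\sigma(t)^{\mathrm t}$. The block matrix $(\sigma(s_j-s_i))_{j,i}$ is therefore real and symmetric, so the inequality extends to complex vectors. The matrix--valued Bochner theorem provides $\Sigma$.

Since $\sigma$ is real, $\Sigma(-\dd\nu)=\overline{\Sigma(\dd\nu)}$. Also, $\Sigma(\R)=\sigma(0)=\mathbf K$. Consequently,
\[
[\Xp(t)]_+=\int_\R(\cos(t\nu)-1)\,\mathrm{Re}\,\Sigma(\dd\nu)\ .
\]
Taking two derivatives in the sense of distributions gives $\mu=\nu^2\mathrm{Re}\,\Sigma$. This proves (i) and, as $\|P_b\|\leq|\mathrm S|(1+\vartheta)$, also (ii). For (iii), use $\sigma(-t)=\sigma(t)^{\mathrm t}$ to write the ordered double time integral as half of the integral over $\R^2$.
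\end{proof}

Condition (\ref{gauge}) cannot be removed, even for KMS states and finite range interactions:

\begin{theorem}[A Gaussian term without gauge invariance]\label{thm example}\mbox{}\newline
Let $|\mathrm S|=2$ and $\vartheta=\lambda=0$. For $d$ large enough, there are a translation invariant nearest neighbor interaction $\IP$, a number $\beta\in(0,\infty)$, and a translation invariant $(\tau,\beta)$--KMS state for which $\mu(\{0\})\neq0$.
\end{theorem}

\begin{proof}
See Section \ref{sec example}.
\end{proof}

\subsection{Continuity in the Anderson Model}

By the \emph{Anderson model} we mean the following special case. One has $\vartheta=0$ and $\lambda>0$, and the $\omega_1(x)$ are independent with a common bounded density. The interaction is only a chemical potential, which we absorb into $h$. The state is the KMS state at some $\beta\in(0,\infty)$, that is, the gauge invariant quasi--free state with symbol $(1+\e^{\beta h})^{-1}$.

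\begin{theorem}[Continuity of the conductivity measure]\label{thm Anderson}\mbox{}\newline
Consider the Anderson model with any $d\geq1$ and $\lambda>0$.\newline
\emph{(i)} No atoms: $\Sigma(\{\nu\})=0$ for every $\nu\in\R$. In particular, the Drude weight vanishes and $\AC(\R\setminus\{0\})=\mathbf K$.\newline
\emph{(ii)} No ballistic motion: $\E\big[\sum_x|x|^2|\langle\ee_x,\e^{-ith}\ee_0\rangle|^2\big]=o(t^2)$ as $t\to\infty$.\newline
\emph{(iii)} Density: if $h$ almost surely has pure point spectrum, then $\Sigma$ is absolutely continuous. In particular, $\sigma(t)\to0$ as $t\to\infty$.
\end{theorem}

\begin{proof}
See Section \ref{sec Anderson}.
\end{proof}

The hypothesis of (iii) holds for $d=1$ \cite{KS} and for large $\lambda$ in any dimension \cite{AM}. The recent preprint \cite{O2} asserts it for $d=2$, the uniform law and all $\lambda>0$. Assertions (i) and (ii) also cover the absolutely continuous spectrum whose existence for $d\geq3$ and weak disorder is asserted in \cite{O1}. Our proofs use neither preprint.

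\section{Epilogue: AC--Conductivity and Compound Poisson Processes}\label{sec epilogue}

When $\Xp$ is a multiple of the identity, \cite[Section 6]{BP2} describes conduction by the L\'evy process in frequency space whose exponent is $\Xp$. A priori, this process has a Brownian component and infinitely many small jumps.

Under (\ref{gauge}), Theorem \ref{thm sum} rules out both. The process is compound Poisson, and it is constant if $\AC=0$. Its jump rate is $\mathbf K_{1,1}-\Sigma_{1,1}(\{0\})$, which is at most $|\mathrm S|(1+\vartheta)$ whatever the interaction and the temperature. For the Anderson model the rate is exactly $\mathbf K_{1,1}$, and the law of the jumps is continuous.

\section{Technical Proofs}\label{sec proofs}

\subsection{Study of the Paramagnetic Conductivity}

Define the summable functions $\tilde{\mathbf F}(x):=\sum_{z\in\Z^d,|z|\leq1}\mathbf F(|x-z|)$ and $\mathbf G:=\tilde{\mathbf F}*\mathbf F(|\cdot|)*\tilde{\mathbf F}$ on $\Z^d$.

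\begin{lemma}[Summability of response functions]\label{lem bound}\mbox{}\newline
The function $\rr(I_{(y,q)},I_{(x,k)};\cdot)$ is $C^3$. For $0\leq m\leq3$,
\begin{align}
|\partial_t^m\rr(I_{(y,q)},I_{(x,k)};t)|&\leq D\e^{D|t|}\,\mathbf G(x-y)\ ,\label{b1}\\
|\partial_t^m\rr(I(u),I(u');t)|&\leq D\e^{D|t|}\,\|u\|_2\|u'\|_2\ .\label{b2}
\end{align}
\end{lemma}

\begin{proof}
Let $B:=I_{(y,q)}$ and $C:=I_{(x,k)}$. Stationarity lets us put one derivative on each entry of the commutator. The first three derivatives of $\rr(B,C;t)$ are
\[
\varrho(i[B,\tau_t(C)])\ ,\qquad\varrho(i[B,\tau_t(\delta C)])\ ,\qquad-\varrho(i[\delta B,\tau_t(\delta C)])\ .
\]
Both $C$ and $\delta(C)$ are sums $\sum_\Lambda C_\Lambda$ of even elements $C_\Lambda\in\mathcal U_\Lambda$ with
\[
\sum_{\Lambda\ni z}\|C_\Lambda\|\leq D\tilde{\mathbf F}(z-x)\ ,\qquad z\in\Z^d\ .
\]
Indeed, $[\Phi_\Lambda,C]$ vanishes unless $\Lambda$ meets $\{x,x+e_k\}$, it is supported in $\Lambda\cup\{x,x+e_k\}$, and $\|\Phi\|_{\mathcal W}\leq D$. The same holds for $B$ and $\delta(B)$ with $y$ in place of $x$. Summing (\ref{LR}) over these decompositions gives (\ref{b1}) for $m\geq1$. The case $m=0$ follows by integration, and (\ref{b2}) follows from Young's inequality.
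\end{proof}

\begin{lemma}[Infinite volume limit and ergodicity]\label{lem ergodic}\mbox{}\newline
On a set of full measure, for all profiles $g,g'$,
\begin{align*}
\lim_{l\to\infty}l^{-d}\,\rr\big(I(g^{(l)}),I(g'^{(l)});t\big)&=\int\langle g'(x),\Xp(t)g(x)\rangle\,\dd x\ ,\\
\lim_{l\to\infty}l^{-d}\sum_bg_b^{(l)}g_b'^{(l)}\varrho(P_b)&=-\int\langle g'(x),\mathbf Kg(x)\rangle\,\dd x\ .
\end{align*}
The first limit holds uniformly for $t$ in compacta, together with two derivatives.
\end{lemma}

\begin{proof}
Let $c$ be a bounded random variable. Almost surely,
\begin{equation}\label{erg}
\lim_{l\to\infty}l^{-d}\sum_x\psi(x/l)\,c(\chi_x^{(\Omega)}\omega)=\E[c]\int\psi(x)\,\dd x
\end{equation}
for all compactly supported Riemann integrable $\psi$. For indicator functions of rectangles with rational corners this is the multiparameter pointwise ergodic theorem. The general case follows by approximation from above and below. With $c=\varrho(P_{(0,k)})$ we obtain the second limit.

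Next, apply (\ref{erg}) to the countably many variables $c_{z,k,q,t}:=\rr(I_{(z,q)},I_{(0,k)};t)$ with $t$ rational. By covariance, the left side of the first limit is
\[
\sum_{k,q}\sum_zl^{-d}\sum_xg_q((x+z)/l)\,g'_k(x/l)\,c_{z,k,q,t}(\chi_x^{(\Omega)}\omega)\ .
\]
For fixed $z$, replacing $g_q((x+z)/l)$ with $g_q(x/l)$ causes an error $o(1)$. The sum over $z$ is dominated because of (\ref{b1}). This proves convergence at rational times. The bound (\ref{b2}) and the Arzel\`a--Ascoli theorem complete the proof.
\end{proof}

\subsection{Study of the Linear Response}\label{sec response}

Let $\varepsilon(\eta):=|\eta|+\sum_x\min\{|\eta|,\mathbf G(x)\}$. By dominated convergence, $\varepsilon(\eta)\to0$ as $\eta\to0$.

\begin{lemma}[Uniform linear response]\label{lem response}\mbox{}\newline
Fix $\mathbf A$ and $T>t_0$. Uniformly in $\omega$, $l$, $b$, $|\eta|\leq1$ and $t\in[t_0,T]$,
\[
\Big|j_b(t)-\eta A_b(t)\varrho(P_b)+\eta\int_{t_0}^t\rr\big(I(\partial_sA(s)),I_b;t-s\big)\dd s\Big|\leq D|\eta|\,\varepsilon(\eta)\ .
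\]
\end{lemma}

\begin{proof}
Each summand of $W_r$ has norm at most $D|\eta|$. By (\ref{Duhamel}) and (\ref{LR}),
\begin{equation}\label{close}
\|\tau_{t,s}(B)-\tau_{t-s}(B)\|\leq D|\eta|\ ,\qquad B\in\{I_b,P_b\}\ ,\quad t_0\leq s\leq t\leq T\ .
\end{equation}
Hence $j_b(t)=\rho_t(I_b)-\varrho(I_b)+\eta A_b(t)\varrho(P_b)+\mathcal O(\eta^2)$. The summand of $W_s$ at a bond $b'$ equals $-\eta A_{b'}(s)I_{b'}+\mathcal O(\eta^2)$. So (\ref{Duhamel}), stationarity and (\ref{LR}) give
\[
\rho_t(I_b)-\varrho(I_b)=-\eta\int_{t_0}^t\sum_{b'}A_{b'}(s)\,\varrho\big(i[I_{b'},\tau_{t,s}(I_b)]\big)\,\dd s+\mathcal O(\eta^2)\ .
\]
For $b=(x,k)$ and $b'=(y,q)$, the bounds (\ref{close}) and (\ref{LR}) imply
\[
\|[I_{b'},\tau_{t,s}(I_b)-\tau_{t-s}(I_b)]\|\leq D\min\{|\eta|,\mathbf G(x-y)\}\ .
\]
We may thus replace $\tau_{t,s}$ with $\tau_{t-s}$ at the cost $D|\eta|\varepsilon(\eta)$. An integration by parts finishes the proof. There are no boundary terms, because $A(t_0)=0$ and $\rr(\cdot,\cdot;0)=0$.
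\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Ohm}]
Uniformly in $s$, the bond functions $A(s)$ and $-\partial_sA(s)$ differ from $\mathbf A(s,\cdot)^{(l)}$ and $E_{\mathbf A}(s,\cdot)^{(l)}$ by $o(l^{d/2})$ in $\ell^2$. All of them are supported on $\mathcal O(l^d)$ bonds. Sum Lemma \ref{lem response} against $g^{(l)}$ and divide by $\eta l^d$. The error is $\mathcal O(\varepsilon(\eta))$, uniformly in $l$. The main term does not depend on $\eta$. By (\ref{b2}), Lemma \ref{lem ergodic} and dominated convergence, it tends to the right side of (i). For (ii), note that
\[
\mathbf L(t)-\mathbf L_{\mathrm{th}}(t)=-\eta\int_{t_0}^t\sum_b\partial_sA_b(s)\,j_b(s)\,\dd s
\]
and that $|j_b(s)|\leq D|\eta|$. Apply (i) with $g=E_{\mathbf A}(s,\cdot)$ and use dominated convergence.
\end{proof}

\subsection{Study of a Model Without Gauge Invariance}\label{sec example}

We prove Theorem \ref{thm example} by constructing a state that breaks a continuous symmetry under which $I_{(x,1)}$ is not invariant.

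\medskip\noindent\emph{The interaction.} Write the two annihilation operators at $x$ as $(\gamma_x^1+i\gamma_x^2)/2$ and $(\gamma_x^3+i\gamma_x^4)/2$ with Majorana operators $\gamma_x^a$. Set
\[
\theta_x:=-i\gamma_x^1\gamma_x^2\gamma_x^3\ ,\qquad s_x^a:=\theta_x\gamma_x^a\quad(a=1,2,3)\ ,\qquad c_x:=(\theta_x+i\gamma_x^4)/2\ .
\]
The $s_x^a$ are Pauli matrices and commute at different sites. The $c_x$ satisfy the CAR and commute with all $s_y^a$. Thus $\mathcal U$ is the tensor product of a spin algebra and a CAR algebra. With $y=x+e_1$,
\begin{equation}\label{Ispin}
I_{(x,1)}=\frac i2\sum_{a=1}^4\gamma_x^a\gamma_y^a=\frac12\big(i\theta_x\theta_y\;\vec s_x\cdot\vec s_y+i\gamma_x^4\gamma_y^4\big)\ .
\end{equation}
Choose $\IP$ so that the total interaction $\Phi$ has the formal Hamiltonian
\[
\sum_x\sum_{k=2}^d\vec s_x\cdot\vec s_{x+e_k}+\sum_xi(c_x^*c_{x+e_1}-c_{x+e_1}^*c_x)\ .
\]
It describes independent Heisenberg antiferromagnets in the layers of constant $x_1$, and free fermions. The $\beta$--KMS state $\rho_{\mathrm f}$ of the latter satisfies
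\[
\kappa:=\rho_{\mathrm f}(i\theta_x\theta_{x+e_1})=\frac1{2\pi}\int_{-\pi}^\pi\frac{2\sin p}{1+\e^{2\beta\sin p}}\,\dd p<0\ .
\]

\noindent\emph{The state.} We use the infrared bound and the N\'eel order proved by Dyson, Lieb and Simon \cite{DLS}. For $d$ and $\beta$ large enough, they give the following. A limit $\rho_0$ of periodic Gibbs states of one layer is a KMS state that is invariant under translations and spin rotations. Its two--point function is
\[
\rho_0(s_x^as_y^{a'})=\delta_{a,a'}\int\e^{i\langle p,x-y\rangle}\,\mathfrak g(\dd p)\ ,
\]
where the finite measure $\mathfrak g$ has a bounded density near $p=0$ and an atom of mass $m>0$ at $p=(\pi,\dots,\pi)$.

Let $(-1)^x$ be the parity of a site within the layer. In the GNS representation of $\rho_0$, the space averages of $(-1)^xs_x^a$ converge strongly to a central element $M^a$ with $\|M^a\|\leq1$. This follows from the mean ergodic theorem and the asymptotic commutativity of the averages with local elements. By rotation invariance $M^a$ has mean zero. Hence $\rho_a:=\rho_0((1+M^a)\,\cdot\,)$ is a KMS state of period two, with
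\[
\rho_a\leq2\rho_0\ ,\qquad\rho_a(s_x^{a'})=\delta_{a,a'}(-1)^xm\ .
\]
Let $\tilde\varrho$ be the product of $\rho_{\mathrm f}$, of $\rho_1$ in the even layers, and of $\rho_2$ in the odd layers. Let $\varrho$ be the average of its translates by $\{0,1\}^d$. All these states are $(\tau,\beta)$--KMS, and $\varrho$ is translation invariant. Each translate has a positive form $\qq$, so the form $\tilde\qq$ of $\tilde\varrho$ satisfies $\tilde\qq\leq2^d\qq$.

\medskip\noindent\emph{The lower bound.} Take $\varphi\in C_0^\infty(\R^d;[0,1])$ equal to $1$ on $[-2,2]^d$, and let
\[
C_l:=\sum_{x:\,x_1\text{ even}}\varphi(x/l)s_x^3\ ,\qquad B_l:=\sum_{x\in\Lambda_l}Y_t(I_{(x,1)})\ .
\]
In the state $\tilde\varrho$, the layers contribute independent centered terms to $C_l$. Each has variance at most $Dl^{d-1}$. Indeed, $\rho_1\leq2\rho_0$, the measure $\mathfrak g$ has a bounded density near $0$, and the Fourier transform of $\varphi(\cdot/l)$ in a layer decays faster than any power of $l$ away from $p=0$. So $\tilde\varrho(C_l^2)\leq D|\Lambda_l|$.

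Let $\mathfrak d:=\sum_{x_1\text{ even}}i[s_x^3,\cdot\,]$. It generates rotations of the even layers, which commute with $\tau$. If $x$ lies in an even layer and $y=x\pm e_1$, then $\mathfrak d(\vec s_x\cdot\vec s_y)=2(s_x^1s_y^2-s_x^2s_y^1)$, which has expectation $2m^2$. By (\ref{Ispin}), for all $x$ and $r$,
\[
\tilde\varrho\big(\mathfrak d(\tau_r(I_{(x,1)}))\big)=\tilde\varrho\big(\mathfrak d(I_{(x,1)})\big)=\kappa m^2\ .
\]
By (\ref{LR}), $i[C_l,\tau_r(I_{(x,1)})]-\mathfrak d(\tau_r(I_{(x,1)}))\to0$ uniformly for $x\in\Lambda_l$ and $|r|\leq|t|$. Hence
\[
\lim_{l\to\infty}|\Lambda_l|^{-1}\tilde\varrho(i[C_l,B_l])=t\kappa m^2\ .
\]
Bogoliubov's inequality for KMS states \cite{GW} reads
\[
|\tilde\varrho([C_l,B_l])|^2\leq\beta\,\tilde\varrho(C_l^2)\,\tilde\qq(B_l,B_l)\ .
\]
By (\ref{q3}), $|\Lambda_l|^{-1}\qq(B_l,B_l)\to-2\{\Xp(t)\}_{1,1}$. Therefore $t^2\kappa^2m^4\leq-D\{\Xp(t)\}_{1,1}$, with $D$ independent of $t$. Dominated convergence in (\ref{LK}) now gives
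\[
\mu_{1,1}(\{0\})=\lim_{t\to\infty}\big(-2t^{-2}\{\Xp(t)\}_{1,1}\big)>0\ .
\]
This proves Theorem \ref{thm example}.

\subsection{Study of the Anderson Model}\label{sec Anderson}

Write $V_x:=h_{x,x}$. Let $\mathcal H_x$ and $m_x$ be the cyclic subspace and the spectral measure of $\ee_x$ for $h$. Let $P_{\mathrm{ac}}$ and $P_{\mathrm s}$ be the projections onto the absolutely continuous and singular subspaces of $h$. We use four known results.

\begin{itemize}
\item[(a)] \emph{Spectral averaging} \cite{SW}. If $N$ is a Lebesgue null set that does not depend on $V_x$, then $m_x(N)=0$ for almost every $V_x$.

\item[(b)] \emph{Cyclicity} \cite[Theorem 1.2]{JL}. Almost surely, $\mathrm{Ran}\,P_{\mathrm s}\subset\mathcal H_x$ for every $x$.

\item[(c)] \emph{Rank--one scattering} \cite[Chapter 6]{Y}. Let $\tilde h=h+u\langle\ee_x,\cdot\rangle\ee_x$ with $u\in\R$. The strong limits $\mathsf W_\pm$ of $\e^{it\tilde h}\e^{-ith}P_{\mathrm{ac}}$, as $t\to\pm\infty$, exist and are unitary between the two absolutely continuous subspaces. If $\Pi_x$ projects onto $P_{\mathrm{ac}}\mathcal H_x$ and $G(z):=\langle\ee_x,(h-z)^{-1}\ee_x\rangle$, then
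\[
\mathsf W_+^*\mathsf W_-=P_{\mathrm{ac}}+(s_u(h)-1)\Pi_x\ ,\qquad s_u(E):=\frac{1+u\overline{G(E+i0)}}{1+uG(E+i0)}\ .
\]

\item[(d)] \emph{Two--parameter spectral averaging} \cite[Lemma 3.2]{AW}. For the restriction of $h$ to a finite box, sites $x,y$ in the box, and intervals $\mathcal I,\mathcal I'$,
\[
\E\big[|m_x(\mathcal I)m_y(\mathcal I')-m_y(\mathcal I)m_x(\mathcal I')|\big]\leq D|\mathcal I|\,|\mathcal I'|\ ,
\]
where $D$ does not depend on the box.
\end{itemize}

Following \cite{KLM}, consider the algebra of bounded, measurable, covariant operators on $\ell^2(\Z^d)$, with the trace $\mathcal T(R):=\E[\langle\ee_0,R\ee_0\rangle]$. Let $\mathcal K$ be its completion for the scalar product $\mathcal T(R^*R')$. Then $U_tR:=\e^{ith}R\e^{-ith}$ defines a unitary group $U_t=\int\e^{it\nu}\mathrm P(\dd\nu)$ on $\mathcal K$. Let $X_k$ be the position operators, $\partial_k:=i[X_k,\cdot\,]$ and $v_k:=\partial_kh$. The operator $v_k$ is bounded, self--adjoint and independent of $\omega$. Its matrix elements are purely imaginary.

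The next lemma identifies $\Sigma$, up to normalization, with the measure of \cite{KLM,KM1}.

\begin{lemma}[One--particle representation]\label{lem one}\mbox{}\newline
Let $\mathbf d:=(1+\e^{\beta h})^{-1}$. Then $\Sigma_{k,q}=-|\mathrm S|\,\langle\partial_q\mathbf d,\mathrm P(\cdot)v_k\rangle_{\mathcal K}$.
\end{lemma}

\begin{proof}
The operator $\partial_q\mathbf d$ is bounded, since $\|\partial_q\e^{ith}\|\leq|t|\|v_q\|$ and $\mathbf d$ is a smooth function of the bounded operator $h$. We compare $\sigma_{k,q}(t)$ with $-|\mathrm S|\mathcal T((\partial_q\mathbf d)U_tv_k)$. At $t=0$ the latter equals $|\mathrm S|\mathcal T(\mathbf d\,\partial_q\partial_kh)=\mathbf K_{k,q}$. From $[\mathbf d,h]=0$ we get $[\partial_q\mathbf d,h]=-[\mathbf d,v_q]$. Its time derivative is therefore
\[
|\mathrm S|\,\mathcal T(i[\mathbf d,v_q]U_tv_k)=|\mathrm S|\,\mathcal T(\mathbf d\,i[v_q,U_tv_k])\ .
\]
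Now $I_{(x,k)}$ is the second quantization of the part of $v_k$ on the bond $(x,k)$, and second quantization preserves commutators. By covariance, the last expression is $\partial_t\{\Xp(t)\}_{k,q}$.
\end{proof}

It remains to study the spectral measure of $v:=v_k$ in $\mathcal K$. Fix a site $x$. By the Schur complement formula,
\[
G(z)=\frac1{V_x-\zeta(z)}\ ,\qquad\zeta(z):=z+\langle\xi,(h'-z)^{-1}\xi\rangle\ .
\]
Here $h'$ is the restriction of $h$ to $\Z^d\setminus\{x\}$ and $\xi:=\sum_{|y-x|=1}\ee_y$. The function $\zeta$ does not depend on $V_x$.

\begin{lemma}[The self--energy separates energies]\label{lem sep}\mbox{}\newline
Fix $\nu\neq0$. Let $N_x$ be the set of $E\in\R$ at which $\zeta(E+i0)$ and $\zeta(E+\nu+i0)$ exist, are finite and coincide. Almost surely, $N_x$ is Lebesgue null.
\end{lemma}

\begin{proof}
Let $\mathbf V\in\R^{2d}$ collect the potentials at the neighbors of $x$. A second Schur complement gives
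\[
\zeta(z)=z+\langle\xi,(\mathrm{diag}\,\mathbf V-M(z))^{-1}\xi\rangle\ ,
\]
where $M$ is a $2d\times2d$ matrix Herglotz function that does not depend on $\mathbf V$. Fix the other potentials. For almost every $E$, the limits $M(E+i0)$ and $M(E+\nu+i0)$ exist and are finite. Fix such an $E$.

Outside the zero sets of the two determinants, $\zeta(E+\nu+i0)-\zeta(E+i0)$ is a rational function of $\mathbf V$. It tends to $\nu\neq0$ along $\mathbf V=(r,\dots,r)$ as $r\to\infty$. So it is non--zero for Lebesgue almost every $\mathbf V$. Fubini's theorem gives the claim.
\end{proof}

\begin{lemma}[Absence of atoms]\label{lem atoms}\mbox{}\newline
For every $\nu\in\R$, $\mathrm P(\{\nu\})v=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: Forward and backward averages agree.} By the mean ergodic theorem,
\[
Q_T:=\frac1T\int_0^T\e^{-i\nu t}U_tv\,\dd t
\]
converges to $\mathrm P(\{\nu\})v$ in $\mathcal K$, both as $T\to+\infty$ and as $T\to-\infty$. By covariance, $Q_T\ee_y$ converges in $L^2(\Omega;\ell^2)$ for every $y$. Also, $\|Q_T\|\leq\|v\|$. So there are a sequence $T_n\to\infty$ and a set $\Omega'$ of full measure on which $Q_{T_n}$ and $Q_{-T_n}$ converge strongly to the \emph{same} bounded operator $Q$. We must show that $Q=0$ almost surely.

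We have $\e^{ith}Q\e^{-ith}=\e^{it\nu}Q$, and hence
\begin{equation}\label{inter}
f(h)Q=Qf(h+\nu)
\end{equation}
for all bounded Borel functions $f$. Translates of null sets are null, so $Q$ commutes with $P_{\mathrm{ac}}$ and $P_{\mathrm s}$.

\smallskip\emph{Step 2: $Q$ commutes with scattering at one site.} Fix $x$. By Fubini's theorem, for almost every $\omega$ there are infinitely many $u\neq0$ such that $\tilde h=h+u\langle\ee_x,\cdot\rangle\ee_x$ also comes from a point of $\Omega'$. Call these $u$ admissible, and let $\tilde Q$ be the corresponding limit. For $\psi,\psi'\in\mathrm{Ran}\,P_{\mathrm{ac}}$,
\[
\langle\mathsf W_\pm\psi,\e^{it\tilde h}v\e^{-it\tilde h}\mathsf W_\pm\psi'\rangle-\langle\psi,\e^{ith}v\e^{-ith}\psi'\rangle\longrightarrow0\ ,\qquad t\to\pm\infty\ .
\]
Averaging along $\pm T_n$ gives $\mathsf W_\pm^*\tilde Q\mathsf W_\pm=QP_{\mathrm{ac}}$ for both signs. Since the two wave operators have the same range, $Q$ commutes with the unitary operator $\mathsf W_+^*\mathsf W_-$ on $\mathrm{Ran}\,P_{\mathrm{ac}}$.

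On $\mathrm{Ran}\,\Pi_x$, the operator $h$ is unitarily equivalent to multiplication by $E$ in $L^2(\mathrm{Im}\,G(E+i0)\dd E)$. Moreover, $s_u(E)\neq1$ wherever $\mathrm{Im}\,G(E+i0)>0$. By (c), $\Pi_x$ is the spectral projection of $\mathsf W_+^*\mathsf W_-$ for the unit circle minus $\{1\}$. Hence $Q$ commutes with $\Pi_x$ and with $s_u(h)\Pi_x$.

\smallskip\emph{Step 3: The case $\nu=0$.} Here $Q$ is self--adjoint and commutes with $h$. By (b), $\Pi_x+P_{\mathrm s}$ is the projection onto $\mathcal H_x$, so $Q$ preserves $\mathcal H_x$. By cyclicity, $Q\ee_x=f(h)\ee_x$ for some bounded real function $f$. As $h$ is a real matrix, $Q\ee_x$ has real entries.

On the other hand, the entrywise complex conjugate of $Q_T$ is $-Q_{-T}$. So the entries of $Q$ are purely imaginary. Thus $Q\ee_x=0$ for every $x$.

\smallskip\emph{Step 4: The case $\nu\neq0$, absolutely continuous part.} Step 2 and (\ref{inter}) give
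\[
Q\,\big(s_u(h+\nu)-s_u(h)\big)\Pi_x=0\ .
\]
Therefore $Q\one_{Z_u}(h)\Pi_x=0$, where $Z_u:=\{E:s_u(E+\nu)\neq s_u(E)\}$. By Lemma \ref{lem sep}, the numbers $G_1:=G(E+i0)$ and $G_2:=G(E+\nu+i0)$ are finite and distinct for almost every $E$. The condition $E\notin Z_u$ says that $(1+uG_1)(1+u\overline{G_2})$ is real, that is,
\[
\mathrm{Im}\,G_1-\mathrm{Im}\,G_2+u\,\mathrm{Im}(G_1\overline{G_2})=0\ .
\]
If this holds for two values of $u$, then $\mathrm{Im}\,G_1=\mathrm{Im}\,G_2$ and $G_1\overline{G_2}$ is real. When $\mathrm{Im}\,G_1>0$, this forces $G_1=G_2$. So the sets $Z_u$ of two admissible values cover almost every $E$ with $\mathrm{Im}\,G_1>0$. It follows that $Q\Pi_x=0$. In particular $QP_{\mathrm{ac}}\ee_x=0$ for every $x$, and $QP_{\mathrm{ac}}=0$.

\smallskip\emph{Step 5: The case $\nu\neq0$, singular part.} The singular part of $m_x$ is carried by the set where $|G(E+i0)|=\infty$, which is $Z:=\{E:\zeta(E+i0)=V_x\}$. By (b), $\one_Z(h)P_{\mathrm s}=P_{\mathrm s}$.

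Now $Z\cap(Z-\nu)\subset N_x$, and $N_x$ is a null set that does not depend on $V_x$. By (a) and (b), $\one_{N_x}(h)P_{\mathrm s}=0$ almost surely. With (\ref{inter}) we conclude that
\[
QP_{\mathrm s}=\one_Z(h)\,Q\,\one_Z(h)P_{\mathrm s}=Q\,\one_{Z\cap(Z-\nu)}(h)P_{\mathrm s}=0\ .\qedhere
\]
\end{proof}

\begin{lemma}[Distinct energies have distinct profiles]\label{lem profiles}\mbox{}\newline
Almost surely, there are no real numbers $E\neq E'$ and nowhere vanishing functions $\psi,\psi':\Z^d\to\R$ with $h\psi=E\psi$, $h\psi'=E'\psi'$ and $|\psi|=|\psi'|$.
\end{lemma}

\begin{proof}
Write $\psi'(x)=\epsilon_x\psi(x)$ with $\epsilon_x=\pm1$. The two equations imply
\[
\psi(x)=\frac1{E'-E}\sum_{|y-x|=1}(1-\epsilon_x\epsilon_y)\psi(y)\ ,\qquad V_x=E+\sum_{|y-x|=1}\frac{\psi(y)}{\psi(x)}\ .
\]
Fix an integer $L$ and one of the finitely many sign patterns on $\Lambda_{L+2}$. The lattice is bipartite. So the first identity expresses $\psi$ on $\Lambda_{L+1}$ as a rational function of $E$, $E'$ and the values of $\psi$ at the odd sites of $\Lambda_{L+2}$. By the second identity, $(V_x)_{x\in\Lambda_L}$ lies in the image of a smooth map defined on an open set of dimension at most $3+|\Lambda_{L+2}|/2$. For large $L$ this is smaller than $|\Lambda_L|$, so the image is Lebesgue null.
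\end{proof}

\begin{lemma}[Absolute continuity]\label{lem ac}\mbox{}\newline
If $h$ almost surely has pure point spectrum, then $\mathrm P(N)v=0$ for every Borel null set $N\subset\R\setminus\{0\}$.
\end{lemma}

\begin{proof}
By (b), every $\ee_x$ is cyclic. So the eigenvalues $E$ are simple, and the normalized real eigenfunctions $\psi_E$ vanish nowhere.

Fix $y\neq0$ and consider the signed measure $\mathfrak m:=m_0\otimes m_y-m_y\otimes m_0$ on $\R^2$. The restrictions of $h$ to boxes converge strongly to $h$. By (a), the endpoints of a given interval are almost surely not eigenvalues. Hence (d) carries over to infinite volume:
\[
\E\big[|\mathfrak m(\mathcal I\times\mathcal I')|\big]\leq D|\mathcal I|\,|\mathcal I'|\ .
\]
Let $O\subset\R^2$ be open. The total variation $|\mathfrak m|(O)$ is the increasing limit, as $n\to\infty$, of $\sum_R|\mathfrak m(R)|$, the sum being over the half--open dyadic squares $R\subset O$ of side $2^{-n}$. So $\E[|\mathfrak m|(O)]\leq D|O|$. By outer regularity, $|\mathfrak m|$ almost surely vanishes on the null set $\{(E,E'):E-E'\in N\}$.

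Almost surely, any two eigenvalues with $E-E'\in N$ thus satisfy
\[
\psi_E(0)^2\psi_{E'}(y)^2=\psi_E(y)^2\psi_{E'}(0)^2\ ,\qquad y\in\Z^d\ .
\]
Lemma \ref{lem profiles}, applied to $\psi_E/\psi_E(0)$ and $\psi_{E'}/\psi_{E'}(0)$, shows that there is almost surely no such pair.

Finally, $\mathcal T\circ U_s=\mathcal T$. Averaging over $s$ gives $\mathcal T(R)=\E[\sum_{E'}\psi_{E'}(0)^2\langle\psi_{E'},R\psi_{E'}\rangle]$ for every bounded covariant $R$. With $R=v\,U_tv$ we obtain
\[
\langle v,U_tv\rangle_{\mathcal K}=\E\Big[\sum_{E,E'}\psi_{E'}(0)^2\,|\langle\psi_E,v\psi_{E'}\rangle|^2\,\e^{it(E-E')}\Big]\ .
\]
The spectral measure of $v$ therefore gives no mass to $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Anderson}]
Assertion (i) follows from Lemmata \ref{lem one} and \ref{lem atoms} and Theorem \ref{thm sum} (ii). For (ii), note that $\e^{ith}X_k\e^{-ith}\ee_0=-\int_0^t(U_sv_k)\ee_0\,\dd s$. By the mean ergodic theorem,
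\[
\lim_{t\to\infty}t^{-2}\,\E\big[\|X_k\e^{-ith}\ee_0\|^2\big]=\|\mathrm P(\{0\})v_k\|_{\mathcal K}^2=0\ .
\]
Assertion (iii) follows from Lemmata \ref{lem one}, \ref{lem atoms} and \ref{lem ac} and the Riemann--Lebesgue lemma.
\end{proof}

\begin{thebibliography}{BPH2}

\bibitem[AM]{AM} \textsc{M. Aizenman and S. Molchanov}, Localization at large disorder and at extreme energies: an elementary derivation, \textit{Commun. Math. Phys.} \textbf{157} (1993) 245--278.

\bibitem[AW]{AW} \textsc{M. Aizenman and S. Warzel}, On the joint distribution of energy levels of random Schr\"odinger operators, \textit{J. Phys. A} \textbf{42} (2009) 045201. arXiv:0804.4231.

\bibitem[BP1]{BP1} \textsc{J.-B. Bru and W. de Siqueira Pedra}, Microscopic Conductivity of Lattice Fermions at Equilibrium -- Part II: Interacting Particles. arXiv:1702.08881.

\bibitem[BP2]{BP2} \textsc{J.-B. Bru and W. de Siqueira Pedra}, From the 2nd Law of Thermodynamics to AC--Conductivity Measures of Interacting Fermions in Disordered Media, \textit{Math. Models Methods Appl. Sci.} \textbf{25} (2015) 2587. arXiv:1703.02276.

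\bibitem[BP3]{BP3} \textsc{J.-B. Bru and W. de Siqueira Pedra}, \textit{Lieb--Robinson Bounds for Multi--Commutators and Applications to Response Theory}, Springer, 2017. arXiv:1702.08869.

\bibitem[BPH1]{BPH1} \textsc{J.-B. Bru, W. de Siqueira Pedra and C. Hertling}, AC--Conductivity Measure from Heat Production of Free Fermions in Disordered Media. arXiv:1611.07740.

\bibitem[BPH2]{BPH2} \textsc{J.-B. Bru, W. de Siqueira Pedra and C. Hertling}, Macroscopic Conductivity of Free Fermions in Disordered Media, \textit{Rev. Math. Phys.} \textbf{26} (2014) 1450008.

\bibitem[DLS]{DLS} \textsc{F. J. Dyson, E. H. Lieb and B. Simon}, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, \textit{J. Stat. Phys.} \textbf{18} (1978) 335--383.

\bibitem[GW]{GW} \textsc{J. C. Garrison and J. Wong}, Bogoliubov inequalities for infinite systems, \textit{Commun. Math. Phys.} \textbf{26} (1972) 1--5.

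\bibitem[JL]{JL} \textsc{V. Jak\v{s}i\'c and Y. Last}, Simplicity of singular spectrum in Anderson--type Hamiltonians, \textit{Duke Math. J.} \textbf{133} (2006) 185--204.

\bibitem[KLM]{KLM} \textsc{A. Klein, O. Lenoble and P. M\"uller}, On Mott's formula for the ac-conductivity in the Anderson model, \textit{Ann. of Math.} \textbf{166} (2007) 549--577.

\bibitem[KM1]{KM1} \textsc{A. Klein and P. M\"uller}, The conductivity measure for the Anderson model, \textit{J. Math. Phys. Anal. Geom.} \textbf{4} (2008) 128--150.

\bibitem[KM2]{KM2} \textsc{A. Klein and P. M\"uller}, Ac-conductivity and electromagnetic energy absorption for the Anderson model in linear response theory. arXiv:1403.0286.

\bibitem[Kl]{Kl} \textsc{F. Klopp}, Decorrelation estimates for the eigenlevels of the discrete Anderson model in the localized regime. arXiv:1004.1261.

\bibitem[KS]{KS} \textsc{H. Kunz and B. Souillard}, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires, \textit{Commun. Math. Phys.} \textbf{78} (1980) 201--246.

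\bibitem[O1]{O1} \textsc{OpenAI}, Absolutely Continuous Spectrum for Weak-Disorder Anderson Models in Dimensions at Least Three (2026). Preprint, github.com/openai/math.

\bibitem[O2]{O2} \textsc{OpenAI}, Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder (2026). Preprint, github.com/openai/math.

\bibitem[PW]{PW} \textsc{W. Pusz and S. L. Woronowicz}, Passive states and KMS states for general quantum systems, \textit{Commun. Math. Phys.} \textbf{58} (1978) 273--290.

\bibitem[Si]{Si} \textsc{B. Simon}, Absence of ballistic motion, \textit{Commun. Math. Phys.} \textbf{134} (1990) 209--212.

\bibitem[SW]{SW} \textsc{B. Simon and T. Wolff}, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, \textit{Comm. Pure Appl. Math.} \textbf{39} (1986) 75--90.

\bibitem[SWZ]{SWZ} \textsc{D. J. Scalapino, S. R. White and S. Zhang}, Insulator, metal, or superconductor: The criteria, \textit{Phys. Rev. B} \textbf{47} (1993) 7995--8007.

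\bibitem[Y]{Y} \textsc{D. R. Yafaev}, \textit{Mathematical Scattering Theory: General Theory}, American Mathematical Society, 1992.

\end{thebibliography}
\end{document}
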